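\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thmintro}{Theorem \ref{main}}
\newtheorem*{corintro}{Corollary \ref{realization}}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\cdga}{cdga}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
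\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bW}{\mathbf W}
\newcommand{\Sp}{\mathrm{Sp}^{\mathrm{gl}}}
\newcommand{\ucom}{\mathrm{UCom}}
\newcommand{\pure}{\mathrm{pure}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{An algebraic model for rational global homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify rational global spectra, indexed on all compact Lie groups, with differential graded objects in an explicit abelian tensor category. We also give an algebraic model for rational ultra-commutative ring spectra. The proof treats geometric fixed points like the underlying object of a filtered object, and splits the weight filtration on the chains of Stiefel varieties.
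\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Equivariant K-theory, bordism and Borel cohomology are each defined for all compact Lie groups at once, with restriction maps along all homomorphisms. Global homotopy theory, in the form given to it by Schwede \cite{Sch}, studies such theories. They are represented by \emph{global spectra}, and those with power operations by \emph{ultra-commutative ring spectra}. A basic question about any stable homotopy theory is what remains of it after tensoring with $\Q$. One hopes for an \emph{algebraic model}: an abelian category, defined without reference to spectra, whose differential graded objects have the same homotopy theory.

Let us recall the answer when only finite groups are taken into account. A global spectrum $X$ has geometric fixed point homotopy groups $\Phi^G_*X$, and these are contravariantly functorial for conjugacy classes of surjective homomorphisms. Schwede proves that rational global spectra for finite groups are equivalent to chain complexes of such functors \cite[\S4.5]{Sch}. This model has been studied further in \cite{Wim17,BBPSW}. The proof depends on the rational vanishing of the higher equivariant stable stems, which fails for the circle group. We know of no algebraic model in the literature for any global family containing a group of positive dimension.

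For a single compact Lie group the corresponding question is a conjecture of Greenlees \cite{Gre06}; see \cite{Gre99,GS,BBG,Gre25,Gre26} for results on it. Models for single groups do not answer the global question. Global spectra form a partially lax limit of the equivariant categories over an $\infty$-category whose mapping spaces have nontrivial rational homology \cite{LNP}, and this whole diagram would have to be made algebraic. We take another route, and neither use nor construct models for single groups.

Our model consists of what we call \emph{meromorphic modules}. Such an object has a graded vector space $M(G)$ for each compact Lie group $G$. An element of $M(K)$ can be restricted along every homomorphism $\alpha:G\to K$. The result is an invariant formal series on the Lie algebra of the centralizer of $\alpha$, with coefficients in $M(G)$ and with poles along an Euler class. Meromorphic modules form a Grothendieck abelian category $\cA$ in which kernels, cokernels and tensor products are computed one group at a time. A variant $\cA_\fn$ has in addition norm maps $M(H)\to M(G)$ for subgroups of finite index.

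\begin{thmintro}
\mbox{}
\begin{enumerate}
\item The symmetric monoidal $\infty$-category of rational global spectra is equivalent to that of differential graded objects in $\cA$, with quasi-isomorphisms inverted.
\item The $\infty$-category of rational ultra-commutative ring spectra is equivalent to that of commutative differential graded algebras in $\cA_\fn$, with quasi-isomorphisms inverted.
\end{enumerate}
In both cases the homology at $G$ of the object corresponding to $X$ is $\Phi^G_*X$.
\end{thmintro}

The same holds for every global family of compact Lie groups (Corollary~\ref{families}). Using objects with zero differential, we obtain a supply of global cohomology theories.

\begin{corintro}
Every object of $\cA$ is the homology of a rational global spectrum, and every commutative monoid in $\cA_\fn$ is the homology of a rational ultra-commutative ring spectrum. Both realizations are functorial.
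\end{corintro}

The proof has a parallel in Gallauer's treatment of filtered modules \cite[\S\S2, 3, 5]{Gal}, which builds on work of Schneiders and Schapira. There a filtered module is viewed as a presheaf on the poset $\Z$. Presheaves form an abelian tensor category under Day convolution, and the transition maps define an element $\beta$. The underlying module is the colimit along $\beta$. By computing this colimit on representables, one sees that passing to the underlying module is a localization.

Geometric fixed points have the same shape:
\begin{equation*}
\Phi^G_*X=\colim\bigl(\pi^G_*(X)\xrightarrow{\beta}\pi^G_*(S^{V_1}\wedge X)\xrightarrow{\beta}\pi^G_*(S^{V_2}\wedge X)\xrightarrow{\beta}\cdots\bigr),
\end{equation*}
where the $V_i$ exhaust the representations without fixed vectors and $\beta$ is an Euler class. The role of $\Z$ is played by a graded category of pairs $(G,V)$. In Section~\ref{sec:presheaves} we show that $\cA$ is the category of presheaves on it, modulo those whose colimits along $\beta$ vanish. In Section~\ref{sec:main} we show that rational global spectra are the same quotient of the derived category of presheaves.

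For this last step the graded category has to be realized coherently in global spectra. Here a second filtration enters. The relevant morphism spaces are Thom spaces over fixed loci in quotients of Stiefel varieties, so their chains have a weight filtration. Cirici and Horel \cite{CH} identify the underlying object of this filtration with its associated graded, compatibly with products. Our varieties are not pure, so this does not make their chains formal. But they are smooth, which gives a coherent map from the pure part of their homology to their chains (Section~\ref{sec:weights}). The impure part disappears in the colimit along $\beta$. Section~\ref{sec:ucom} repeats the argument with an operad in place of the category.

We should credit some further ideas. The use of Hodge theory to prove formality goes back to \cite{DGMS}, and weights are applied to Borel-equivariant derived categories in \cite{SVW}. Products over subgroups with Euler classes inverted appear in Greenlees's model for the circle \cite{Gre99}. Global spectra are presented by diagrams indexed on groups and representations in \cite{LNP}. Norms on geometric fixed points come from the diagonal of \cite{HHR}, and Wimmer \cite{Wim19} used them to model genuine commutative rings for a finite group. We claim no novelty for the restriction of either part of the theorem to finite groups.

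\section*{Conventions}

Groups are compact Lie groups, taken from a fixed set which contains every isomorphism type and is closed under products and closed subgroups. We write $G_\CC$ for the complexification of $G$. Representations are finite dimensional and unitary, $\dim$ is complex dimension, and $\bar V=V/V^G$ for a $G$-representation $V$.

Homology has rational coefficients and gradings are homological. For a graded vector space $N$ we put $H^*(BG;N)=\Hom(H_*BG,N)$. Recall that $H_*BG$ is even and of finite type. The Euler class of a representation or vector bundle is written $e(-)$.

Categories of spectra and derived categories are $\infty$-categories. For a small dg category $\mathcal E$ we write $\cD(\mathcal E)$ for the derived category of right dg modules. It carries the Day convolution product if $\mathcal E$ is symmetric monoidal. Operads are coloured and symmetric.

\section{Category of meromorphic modules}\label{sec:model}

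In this section we define the algebraic models. The definition is set up so as to cover the cases with and without norms together.

An \emph{arrow} $\alpha:G\rightsquigarrow K$ of degree $n\geq1$ is a homomorphism $G\to\Sigma_n\wr K$. We write $Z_\alpha\subset\Sigma_n\wr K$ for its centralizer. Up to canonical isomorphism, $H_*BZ_\alpha$ depends only on the conjugacy class of $\alpha$. If $\gamma:L\rightsquigarrow G$ has degree $l$, the composite $\alpha\gamma$ is
\begin{equation*}
L\to\Sigma_l\wr G\to\Sigma_l\wr(\Sigma_n\wr K)\subset\Sigma_{ln}\wr K.
\end{equation*}
The diagonal embedding of $Z_\alpha$ and the map $\Sigma_l\wr\alpha$ on $Z_\gamma$ combine to a homomorphism
\begin{equation*}
\mu:Z_\alpha\times Z_\gamma\to Z_{\alpha\gamma}.
\end{equation*}
We use three classes of arrows, each closed under composition:
\begin{itemize}
\item $\fh$, the arrows of degree one, that is, all homomorphisms;
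\item $\fn$, the arrows for which $G$ acts transitively on $\{1,\dots,n\}\times\pi_0K$;
\item $\fs=\fh\cap\fn$, the homomorphisms which are surjective on $\pi_0$.
\end{itemize}
Fix one of these classes and call it $\fc$. Arrows are taken in $\fc$ unless we say otherwise.

For a $K$-representation $W$, let $\alpha^*W$ be $W^n$ as a representation of $G\times Z_\alpha$. Write $\alpha^*W=W^\alpha\oplus W_\alpha$, where $W^\alpha$ is the space of $G$-fixed vectors and $W_\alpha$ its complement. Since $L$ is transitive on $\{1,\dots,l\}$, we have
\begin{equation}\label{eq:fixed}
\mu^*W^{\alpha\gamma}=W^\alpha\oplus(W_\alpha)^\gamma
\end{equation}
as representations of $Z_\alpha\times Z_\gamma$.

\begin{dfn}
Let $M=(M(G))_G$ be a family of graded vector spaces. A \emph{fraction} of degree $d$ at $K$, written $x=(x_\alpha)/e_W$, consists of
\begin{itemize}
\item a $K$-representation $W$ with $W^K=0$, taken up to isomorphism;
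\item an element $x_\alpha\in H^*(BZ_\alpha;M(G))$ of degree $d-2\dim W^\alpha$, for every $G$ and every conjugacy class of arrows $\alpha:G\rightsquigarrow K$.
\end{itemize}
A \emph{germ} is an element of the filtered colimit of the spaces of fractions along the maps
\begin{equation*}
(x_\alpha)/e_W\longmapsto\bigl(e(U^\alpha)\,x_\alpha\bigr)/e_{W\oplus U}.
\end{equation*}
We write $\cG M(K)$ for the graded vector space of germs at $K$.
\end{dfn}

We next explain how to expand a fraction $x$ with denominator $e_W$ around an arrow $\alpha:G\rightsquigarrow K$. Informally, the expansion is $\gamma\mapsto\mu^*x_{\alpha\gamma}/e((W_\alpha)^\gamma)$, regarded as a power series in the variables of $Z_\alpha$.

Let $\xi\in H_{\leq k}BZ_\alpha$. Choose a $G$-representation $V$ with $V^G=0$ and, for all $\gamma:L\rightsquigarrow G$, homogeneous elements $f_\gamma$ such that
\begin{equation}\label{eq:inverse}
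f_\gamma\cdot e\bigl((W_\alpha)^\gamma\bigr)=e(V^\gamma)\qquad\text{in }\ (H^*BZ_\alpha/H^{>k})\otimes H^*BZ_\gamma.
\end{equation}
This is possible. Indeed, put $e=e((W_\alpha)^\gamma)$ and let $e_0$ be its restriction to $Z_\gamma$. Then $(e_0-e)^{k+1}=0$ in this ring, so we may take $V=(W_\alpha)^{\oplus(k+1)}$ and $f_\gamma=\sum_{j=0}^k(e_0-e)^je_0^{k-j}$. Now define
\begin{equation}\label{eq:expansion}
\partial_\alpha x(\xi)=\Bigl((f_\gamma\cdot\mu^*x_{\alpha\gamma})(\xi\times-)\Bigr)_\gamma\Big/e_V\ \in\ \cG M(G).
\end{equation}
For a second choice $(V',f'_\gamma)$ we have $f_\gamma\, e(V'^\gamma)=f_\gamma f'_\gamma\, e=f'_\gamma\, e(V^\gamma)$. Hence the germ \eqref{eq:expansion} is independent of the choices.

\begin{dfn}\label{def:model}
A \emph{meromorphic module} for $\fc$ is a family $M$ of graded vector spaces together with linear maps $\sigma:M(K)\to\cG M(K)$ of degree zero. We require that for each homogeneous $m\in M(K)$ the germ $\sigma(m)$ is represented by a fraction $x$ such that
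\begin{enumerate}
\item $x_{\id}(1)=m$, where $1\in H_0BZ_{\id}$ is the class of a point;
\item $\sigma(x_\alpha(\xi))=\partial_\alpha x(\xi)$ for all $\alpha$ and all $\xi\in H_*BZ_\alpha$.
\end{enumerate}
Morphisms are families of linear maps commuting with $\sigma$. We denote this category by $\cA_\fc$.
\end{dfn}

By \eqref{eq:fixed}, both conditions persist when the denominator of $x$ is enlarged. The tensor product is given by $(M\otimes M')(G)=M(G)\otimes M'(G)$ and
\begin{equation*}
\sigma(m\otimes m')=(x_\alpha\cup x'_\alpha)/e_{W\oplus W'}.
\end{equation*}
It satisfies (2) because solutions of \eqref{eq:inverse} for $W$ and $W'$ multiply to a solution for $W\oplus W'$.

A \emph{dg object} of $\cA_\fc$ is an object with a square-zero endomorphism of degree $-1$. A morphism of dg objects is a \emph{quasi-isomorphism} if it is one at each group. We write $\cD(\cA_\fc)$ for the $\infty$-category obtained by inverting quasi-isomorphisms. It is symmetric monoidal, since the tensor product preserves them. We write $\cdga(\cA_\fc)$ for the $\infty$-category obtained in the same way from strictly commutative monoids in dg objects.

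\begin{lem}\label{h=s}
Forgetting the components outside $\fs$ is an isomorphism $\cA_\fh=\cA_\fs$. We denote this category by $\cA$.
\end{lem}
\begin{proof}
Let $U$ be the reduced regular representation of $\pi_0K$. If $\alpha\in\fs$ then $U^\alpha=0$. If $\alpha\in\fh\smallsetminus\fs$ then $U^\alpha\neq0$ and $Z_\alpha$ acts on it through a finite group, so $e(U^\alpha)=0$. Enlarging the denominator by $U$ therefore kills the components outside $\fs$ and leaves the others unchanged. So the two notions of germ agree. If $\alpha\notin\fs$ then $\alpha\gamma\notin\fs$ for all $\gamma$, so condition (2) at $\alpha$ reads $0=0$ for such a fraction.
\end{proof}

\begin{rmk}\label{examples}
\begin{enumerate}
\item For a homomorphism in $\fs$ between finite groups, $W^\alpha=0$ and $H_*BZ_\alpha=\Q$. If only finite groups are allowed, a meromorphic module is thus a contravariant functor on conjugacy classes of surjections.
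\item For $K=U(1)$ every centralizer is $U(1)$. An element of $M(U(1))$ restricts to a Laurent series with coefficients in $M(C_n)$ for every $n$, and only finitely many of these series have a pole.
\item A subgroup $H\subset G$ of finite index $n$ gives the monomial homomorphism $\nu:G\to\Sigma_n\wr H$, which lies in $\fn$. For $M\in\cA_\fn$, the norm map $M(H)\to M(G)$ is $m\mapsto x_\nu(1)$.
\end{enumerate}
\end{rmk}

\section{Presheaves on representations}\label{sec:presheaves}

We now describe $\cA_\fc$ as a quotient of a presheaf category. The indexing category is built from the homology of algebraic varieties.

Let $\cB$ be the category of pairs $(E,B)$ of a smooth complex variety and a smooth closed subvariety. A morphism is a map $f:E\to E'$ with $f^{-1}(B')\subset B$. The product of varieties makes $\cB$ symmetric monoidal. A vector bundle is an object of $\cB$ by means of its zero section. The mixed Hodge structure on $H_n(E,E\smallsetminus B)$ has weights $\leq-n$ \cite{Del}. We write $H^\pure_n(E,B)$ for its quotient of weight $-n$. This defines a symmetric monoidal functor $H^\pure_*$ from $\cB$ to graded vector spaces.

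For complex vector spaces $W$ and $V$, put
\begin{align*}
\Emb(W,V)&=\{(i:W\to V,\ r:V\to W)\mid ri=\id\},\\
E(W,V)&=\{(i,r,v)\mid(i,r)\in\Emb(W,V),\ v\in\ker r\}.
\end{align*}
The second variety is a vector bundle over the first. Direct sum and the composition $(i',r',v')\circ(i,r,v)=(i'i,rr',v'+i'v)$ are morphisms in $\cB$.

A \emph{colour} is a pair $(G,V)$ with $V$ a faithful $G$-representation. For $\fc\neq\fh$ we also require $V\neq0$. Take colours $a=(G,V)$ and $c_i=(K_i,W_i)$ for $1\leq i\leq m$, where $m\geq0$. Take integers $n_i\geq1$, all equal to $1$ unless $\fc=\fn$. The group $\Gamma=\prod_i\Sigma_{n_i}\wr K_i$ acts faithfully on $\bW=\bigoplus_iW_i^{n_i}$, so the reductive group $\Gamma_\CC$ acts freely on the smooth affine variety $\Emb(\bW,V)$.

A $G$-fixed point of the quotient determines a homomorphism $G\to\Gamma_\CC$ up to conjugacy. This conjugacy class is locally constant, and contains a unique conjugacy class of homomorphisms $\alpha=(\alpha_i):G\to\Gamma$. Thus, with $Z_\alpha=\prod_iZ_{\alpha_i}$,
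\begin{equation}\label{eq:components}
\bigl(\Emb(\bW,V)/\Gamma_\CC\bigr)^G=\coprod_{[\alpha]}B_\alpha(V),\qquad B_\alpha(V)=\Emb^G(\alpha^*\bW,V)/(Z_\alpha)_\CC.
\end{equation}
On $B_\alpha(V)$ we have the bundle of $G$-representations $N=\ker r$. The part of $(E(\bW,V)/\Gamma_\CC)^G$ over $B_\alpha(V)$ is the vector bundle $N^G$. Let
\begin{equation*}
J(a;c_1,\dots,c_m)\in\cB
\end{equation*}
be the disjoint union of these vector bundles, over all $(n_i)$ and all $[\alpha]$ with every $\alpha_i$ in $\fc$. Only finitely many are nonempty.

These objects form an operad $J=J_\fc$ in $\cB$. To substitute $\zeta\in J(c_i;d_1,\dots,d_l)$ in the $i$th place, precompose with the $n_i$-fold direct sum of $\zeta$. This is well defined because that sum is fixed by $\Sigma_{n_i}\wr K_i$ in the appropriate quotient. For $\fc=\fh$ the operad comes from a symmetric monoidal $\cB$-category, with
\begin{equation*}
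(G,V)\otimes(K,W)=(G\times K,V\oplus W).
\end{equation*}

Applying $H^\pure_*$ gives an operad $J^0$ in graded vector spaces. We regrade it by even shifts attached to the colours:
\begin{equation}\label{eq:regrade}
J^0(a;c_1,\dots,c_m)_d=H^\pure_{d+2\dim V^G-2\sum_i\dim W_i^{K_i}}\,J(a;c_1,\dots,c_m).
\end{equation}
The Thom isomorphism identifies the $\alpha$-summand with a shift of the pure homology of $B_\alpha(V)$. For $m=1$, the degree $d$ part of this summand is $H^\pure_{d+2\dim\bar W^\alpha}B_\alpha(V)$.

\begin{lem}\label{composition}
\begin{enumerate}
\item Given $\alpha$ and $k$, for all large $V$ the map $H_{\leq k}B_\alpha(V)\to H_{\leq k}BZ_\alpha$ is bijective and $H_{\leq k}B_\alpha(V)$ is pure.
\item Let $\xi$ be in the $\alpha$-summand of $J^0(a;c_1,\dots,c_m)$ and $\eta$ in the $\gamma$-summand of $J^0((L,U);a)$. Their composite $\xi\circ\eta$ lies in the $\alpha\gamma$-summand, and its image in $H_*BZ_{\alpha\gamma}$ is $\mu_*((\xi\times\eta)\cap f_\gamma)$. Here $f_\gamma=e(\bar N^\gamma)\in H^*(B_\alpha(V)\times BZ_\gamma)$ satisfies
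\begin{equation*}
f_\gamma\cdot\prod_ie\bigl(((W_i)_{\alpha_i})^\gamma\bigr)=e(\bar V^\gamma).
\end{equation*}
\end{enumerate}
\end{lem}
\begin{proof}
(1) The variety $\Emb^G(\alpha^*\bW,V)$ is homotopy equivalent to a product of complex Stiefel manifolds, whose connectivity tends to infinity with $V$. The cohomology $H^n$ of the classifying space of a linear algebraic group is pure of weight $n$ \cite[III, 9.1]{Del}.

(2) Composition of embeddings is equivariant along $\mu$. Hence the map $B_\alpha(V)\times B_\gamma(U)\to B_{\alpha\gamma}(U)$ covers $B\mu$. Let $N'$ be the complement bundle on $B_\gamma(U)$. The bundle of $L$-fixed vectors on $B_{\alpha\gamma}(U)$ pulls back to
\begin{equation*}
N'^L\oplus N^\gamma=N'^L\oplus N^G\oplus\bar N^\gamma.
\end{equation*}
The operad composition is the inclusion of the first two summands. Under the Thom isomorphisms it is therefore the cap product with $e(\bar N^\gamma)$. The last formula follows from $\bar N\oplus\bigoplus_i(W_i)_{\alpha_i}=\bar V$.
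\end{proof}

Let $\cJ_\fc$ be the graded category of unary operations, with $\cJ_\fc(a,c)=J^0(a;c)$. Let $\Mod(\cJ_\fc)$ be the category of linear presheaves of graded vector spaces on it, and $P_c=\cJ_\fc(-,c)$. For $V\subset V'$, the class of a point of $B_{\id}(V')$ is a morphism of degree zero
\begin{equation*}
\beta:(G,V')\to(G,V).
\end{equation*}
These morphisms are closed under composition. For a presheaf $M$ we put
\begin{equation*}
\varphi^GM=\colim_VM(G,V),
\end{equation*}
the colimit along $\beta$ over the nonzero faithful subrepresentations of a complete $G$-universe. Lemma~\ref{composition}(1) gives
\begin{equation}\label{eq:stalk}
(\varphi^GP_{(K,W)})_d=\bigoplus_{[\alpha:G\rightsquigarrow K]}H_{d+2\dim\bar W^\alpha}BZ_\alpha.
\end{equation}

\begin{pro}\label{quotient}
The functors $\varphi^G$ lift to an exact functor $\varphi:\Mod(\cJ_\fc)\to\cA_\fc$ with a fully faithful right adjoint $\iota$. In particular, $\cA_\fc$ is a Grothendieck abelian category.
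\end{pro}
\begin{proof}
First regard $\varphi=(\varphi^G)$ as a functor to families of graded vector spaces. It is exact and preserves colimits. Its right adjoint is given by $\rho M(c)=\Hom(\varphi P_c,M)$. The induced functor on the Serre quotient $\Mod(\cJ_\fc)/\ker\varphi$ is exact and conservative, and has a right adjoint induced by $\rho$. By Beck's theorem, the Serre quotient is the category of coalgebras for the comonad $\varphi\rho$. It remains to compute this comonad.

By \eqref{eq:stalk}, an element $x\in\rho M(K,W)$ is a fraction with denominator $e_{\bar W}$. Apply Lemma~\ref{composition}(2) to $\xi=\beta:(K,W\oplus U)\to(K,W)$. It shows that $\beta$ multiplies the component $x_\gamma$ by $e(\bar U^\gamma)$. Thus $\varphi\rho=\cG$. The counit evaluates $x$ at the identity of $(K,W)$, which gives $x_{\id}(1)$.

The comultiplication sends $x$ to the fraction with denominator $e_{\bar W}$ whose $\alpha$-component is $\xi\mapsto x\circ\xi\in\cG M(G)$. Given $\xi\in H_kBZ_\alpha$, choose $V$ as in Lemma~\ref{composition}(1). By part (2) of that lemma, $x\circ\xi\in\rho M(G,V)$ is the fraction with denominator $e_{\bar V}$ and $\gamma$-component
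\begin{equation*}
\eta\longmapsto x_{\alpha\gamma}(\xi\circ\eta)=(f_\gamma\cdot\mu^*x_{\alpha\gamma})(\xi\times\eta).
\end{equation*}
Moreover $(\bar V,f_\gamma)$ solves \eqref{eq:inverse} for $W$. It does so for $\bar W$ as well, since $(W_\alpha)^\gamma=(\bar W_\alpha)^\gamma$ by \eqref{eq:fixed} and transitivity. Hence $x\circ\xi=\partial_\alpha x(\xi)$.

The counit and coassociativity axioms for a map $\sigma:M\to\cG M$ are therefore conditions (1) and (2) of Definition~\ref{def:model}.
\end{proof}

The identity map of $V_1\oplus\dots\oplus V_m$ defines a point
\begin{equation*}
\Delta\in J\bigl((G,V_1\oplus\dots\oplus V_m);(G,V_1),\dots,(G,V_m)\bigr).
\end{equation*}
Substituting unary operations in $\Delta$ forms the direct sum of embeddings.

\begin{lem}\label{kunneth}
Substitution in $\Delta$ induces isomorphisms in $\cA_\fc$
\begin{equation*}
\varphi P_{c_1}\otimes\dots\otimes\varphi P_{c_m}\xrightarrow{\sim}\varphi J^0(-;c_1,\dots,c_m).
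\end{equation*}
The resulting maps $\theta:J^0(a;c_1,\dots,c_m)\to\Hom(\varphi P_a,\bigotimes_i\varphi P_{c_i})$ are compatible with permutations and operad composition.
\end{lem}
\begin{proof}
By Lemma~\ref{composition}(1), at each $G$ the map is a sum of K\"unneth isomorphisms $\bigotimes_iH_*BZ_{\alpha_i}\cong H_*BZ_\alpha$. By part (2), the structure map of the target is
\begin{equation*}
\sigma(\xi)=\bigl(\eta\mapsto\mu_*((\xi\times\eta)\cap f_\gamma)\bigr)_\gamma\big/e_{\bar V},
\end{equation*}
and the same formula holds in each factor of the source. For a direct sum of embeddings, $V$ and $N$ are direct sums, so $f_\gamma$ is the product of the classes of the factors. Also, $\mu$ maps $Z_\gamma$ to $\prod_iZ_{\alpha_i\gamma}$ through the diagonal. So the displayed germ is the cup product of the germs of the factors. The last assertion follows from equivariance and associativity of substitution in $\Delta$.
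\end{proof}

\begin{cor}\label{derived-quotient}
The functor $\varphi$ identifies $\cD(\cA_\fc)$ with the Verdier quotient of $\cD(\cJ_\fc)$ by the dg modules $M$ for which all $\varphi^GM$ are acyclic. For $\fc=\fh$ the functor $\varphi:\cD(\cJ_\fh)\to\cD(\cA)$ is symmetric monoidal.
\end{cor}
\begin{proof}
Call a map of dg modules a \emph{$\varphi$-equivalence} if $\varphi$ takes it to a quasi-isomorphism. The adjunction $(\varphi,\iota)$ extends to dg objects. Its counit is invertible and its unit is a $\varphi$-equivalence. So it becomes an equivalence after inverting $\varphi$-equivalences and quasi-isomorphisms. For $\fc=\fh$, Lemma~\ref{kunneth} says that $c\mapsto\varphi P_c$ is symmetric monoidal. Hence so is its colimit preserving extension $\varphi$, and we restrict this to cofibrant dg modules.
\end{proof}

\section{Main result}\label{sec:main}

Let $\Sp$ be the $\infty$-category of orthogonal spectra with global equivalences inverted. Let $\ucom$ be obtained in the same way from commutative orthogonal ring spectra. The subscript $\Q$ denotes the full subcategory of objects whose equivariant homotopy groups are rational.

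\begin{thm}\label{main}
\mbox{}
\begin{enumerate}
\item There is a symmetric monoidal equivalence $\Sp_\Q\simeq\cD(\cA)$. The homology at $G$ of the object corresponding to $X$ is naturally isomorphic to $\Phi^G_*X$.
\item There is an equivalence $\ucom_\Q\simeq\cdga(\cA_\fn)$, compatible with (1) and the forgetful functors.
\end{enumerate}
\end{thm}

In this section we prove (1), up to a proposition whose proof is given in Section~\ref{sec:weights}, and we draw the corollaries. Part (2) is proved in Section~\ref{sec:ucom}.

We need the following facts from \cite[\S\S3.3, 4.1, 4.3]{Sch}. Let $\mathbf O(V,U)$ be the Thom space of the orthogonal complement bundle over the space of real linear isometric embeddings $V\to U$.
\begin{itemize}
\item[(S1)] The global model structure is topological and symmetric monoidal. For $V$ faithful, the orthogonal spectrum $F_{G,V}=\mathbf O(V,-)/G$ is cofibrant. It represents $X\mapsto X(V)^G$, and in the homotopy category it represents $\pi^G_0(S^V\wedge X)$. We have $F_{G,V}\wedge F_{K,W}=F_{G\times K,V\oplus W}$.
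\item[(S2)] For every orthogonal spectrum $X$ the canonical map
\begin{equation*}
\colim_V\pi_{*+2\dim V^G}\bigl(X(V)^G\bigr)\to\colim_V\pi^G_{*+2\dim V^G}(S^V\wedge X)
\end{equation*}
is bijective, and both sides are $\Phi^G_*X$. The functors $\Phi^G_*$ preserve sums and jointly detect global equivalences. Rationally they take derived smash products to tensor products.
\end{itemize}

Replace $E(\bW,V)/\Gamma_\CC$ in the definition of $J$ by the subspace of $\mathbf O(\bW,V)/\Gamma$ which is the Thom space over the complex linear embeddings. This gives an operad $J^u$ in pointed spaces. Its reduced singular chains form a dg operad $\tilde C_*J^u$, which we regrade as in \eqref{eq:regrade}.

\begin{pro}\label{zigzag}
The homology of $\tilde C_*J^u$ is the relative homology of the pairs $J$. There is a zigzag of maps of dg operads from $J^0$ to $\tilde C_*J^u$ with the following properties. The backward maps are quasi-isomorphisms, and the induced map on homology is a section of the projection onto $J^0$. The zigzag is compatible with $\fs\subset\fh$ and $\fs\subset\fn$. For $\fc=\fh$ it gives a zigzag of symmetric monoidal dg functors on unary operations.
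\end{pro}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Let $\cJ^u$ be the pointed topological category of unary operations in $J^u_\fh$. By (S1), $(G,V)\mapsto F_{G,V}$ is a symmetric monoidal topological functor from $\cJ^u$ to cofibrant orthogonal spectra. It extends to a symmetric monoidal left Quillen functor on presheaves of pointed spaces, with right adjoint $X\mapsto(X(V)^G)_{(G,V)}$. Tensoring the underlying $\infty$-categories with $\cD(\Q)$ and using Proposition~\ref{zigzag}, we get a symmetric monoidal, colimit preserving functor
\begin{equation*}
F:\cD(\cJ_\fh)\to\cD(\tilde C_*\cJ^u)\to\Sp_\Q.
\end{equation*}
It sends $P_{(G,V)}$ to the rationalization of $\Sigma^{2\dim V^G}F_{G,V}$. The class $\beta$ lies in the bottom homology group of a Thom space, which is pure. So $F(\beta)$ is induced by the inclusion of a fibre, and corepresents the transition map in (S2). It follows that
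\begin{equation}\label{eq:prorep}
\Phi^G_*X=\colim_V\,[FP_{(G,V)},X]_*\qquad\text{for }X\in\Sp_\Q.
\end{equation}
In particular, $F$ induces a natural map
\begin{equation}\label{eq:compare}
H_*\varphi^GM=\colim_V\,[P_{(G,V)},M]_*\longrightarrow\Phi^G_*FM.
\end{equation}

We claim that \eqref{eq:compare} is bijective. Both sides are homological and preserve sums, so we may take $M=P_c$ with $c=(K,W)$. Suppressing the shifts, the map is then the composite
\begin{multline*}
\colim_V\cJ_\fh((G,V),c)\to\colim_V\tilde H_*\cJ^u((G,V),c)\\
\to\colim_V\tilde H_*\bigl(F_{K,W}(V)^G\bigr)\to\Phi^G_*F_{K,W}\otimes\Q.
\end{multline*}
The first map is a section of the projection to the pure part, which is bijective in the colimit by Lemma~\ref{composition}(1). The second compares complex with real linear embeddings. Both sides decompose as in \eqref{eq:components}, and both spaces of $G$-embeddings $\alpha^*W\to V$ become contractible as $V$ grows. So this map is bijective too. The third is bijective by (S2), since rational homotopy and homology of a spectrum agree. This proves the claim.

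Let $F_*$ be the right adjoint of $F$. By adjunction and \eqref{eq:prorep}, the composite
\begin{equation*}
H_*\varphi^GF_*X\xrightarrow{\sim}\Phi^G_*FF_*X\to\Phi^G_*X
\end{equation*}
is bijective. By (S2), the counit $FF_*X\to X$ is an equivalence. Thus $F$ is a Verdier quotient, and by \eqref{eq:compare} its kernel consists of the $M$ with all $\varphi^GM$ acyclic. By Corollary~\ref{derived-quotient}, $\Sp_\Q$ and $\cD(\cA)$ are symmetric monoidal quotients of $\cD(\cJ_\fh)$ by the same tensor ideal. The resulting equivalence is $\varphi F_*$, and we have just computed its homology.
\end{proof}

\begin{rmk}\label{point-set}
The equivalence can be computed without fibrant replacement. For an orthogonal spectrum $X$, the regraded complexes $\tilde C_*(X(V)^G)$ form a dg module over $\tilde C_*\cJ^u$. Let $YX\in\cD(\cJ_\fh)$ be its restriction along the zigzag. The counit of the Quillen adjunction above gives a natural map $YX\to F_*(X_\Q)$, which is a $\varphi$-equivalence by (S2). So $X_\Q$ corresponds to $\varphi YX$.
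\end{rmk}

\begin{cor}\label{realization}
Every object of $\cA$ is the homology of a rational global spectrum, and every commutative monoid in $\cA_\fn$ is the homology of a rational ultra-commutative ring spectrum. Both realizations are functorial.
\end{cor}
\begin{proof}
Give the object the zero differential and apply Theorem~\ref{main}.
\end{proof}

A \emph{global family} $\cF$ is a nonempty class of groups closed under isomorphisms, closed subgroups and quotients. The $\cF$-global theory is obtained by inverting the maps which induce isomorphisms on $\pi^G_*$ for all $G\in\cF$, or equivalently on $\Phi^G_*$ for all $G\in\cF$. Define $\cA(\cF)$ and $\cA_\fn(\cF)$ as in Section~\ref{sec:model}, using only arrows whose source and target lie in $\cF$.

\begin{cor}\label{families}
Rational $\cF$-global spectra are symmetric monoidally equivalent to $\cD(\cA(\cF))$. Rational $\cF$-global ultra-commutative ring spectra are equivalent to $\cdga(\cA_\fn(\cF))$.
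\end{cor}
\begin{proof}
Keep all colours but use only the functors $\varphi^G$ with $G\in\cF$. The proofs of Proposition~\ref{quotient}, Lemma~\ref{kunneth}, Corollary~\ref{derived-quotient} and Lemma~\ref{strict} below are unchanged. They identify the stated algebraic categories with the localizations of those in Theorem~\ref{main} at the maps which are quasi-isomorphisms at all $G\in\cF$.
\end{proof}

By Remark~\ref{examples}(1), the family of finite groups gives back Schwede's model.

\section{Splitting the weight filtration}\label{sec:weights}

Our aim here is to prove Proposition~\ref{zigzag}. We use two published results.
\begin{itemize}
\item[(H1)] The functor of rational singular chains on smooth complex varieties lifts to a symmetric monoidal $\infty$-functor with values in complexes of mixed Hodge structures, inducing Deligne's structures on homology. Moreover, the weight filtration of rational mixed Hodge structures has a natural splitting compatible with tensor products \cite[\S\S3--6]{CH}.
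\item[(H2)] Let $\mathcal C$ be a small symmetric monoidal category. The $\infty$-category of lax symmetric monoidal functors $\mathcal C\to\cD(\Q)$ is obtained from the model category of such functors to chain complexes by inverting objectwise quasi-isomorphisms \cite[4.1.1]{Hin}; see also \cite[\S2]{CH}.
\end{itemize}

For $(E,B)\in\cB$, let $C_*(E,B)$ denote the singular chains of $E$ relative to $E\smallsetminus B$. The shuffle map makes this a lax symmetric monoidal functor. We regard $H^\pure_*$ as a functor to complexes with zero differential.

\begin{lem}\label{pure-part}
There are lax symmetric monoidal functors from $\cB$ to chain complexes and monoidal natural transformations
\begin{equation*}
H^\pure_*\xleftarrow{\ \sim\ }Q\longrightarrow C_*,
\end{equation*}
where the first is a quasi-isomorphism and the induced map on homology is a section of the projection onto $H^\pure_*$.
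\end{lem}
\begin{proof}
By (H1) there is a symmetric monoidal functor $C^\gr=(C^\gr_w)_{w\in\Z}$ from smooth varieties to the derived category of weight-graded vector spaces, whose sum over $w$ is the functor of singular chains. It extends to a symmetric monoidal, colimit preserving functor on presheaves of pointed spaces. Precompose with the lax symmetric monoidal functor $(E,B)\mapsto E_+/(E\smallsetminus B)_+$. We get a lax symmetric monoidal functor $C^\gr$ on $\cB$ with $\bigoplus_wC^\gr_w\simeq C_*$, and the grading splits the weight filtration on relative homology.

Give weight-graded complexes the t-structure in which $C$ is connective if $H_n(C_w)=0$ for $n+w<0$. Connective objects contain the unit and are closed under tensor products. Hence $\tau_{\geq0}$ is lax symmetric monoidal and $\tau_{\geq0}\to\id$ is a monoidal transformation. The heart is the category of graded vector spaces, and on it the sum over $w$ is the inclusion of complexes with zero differential.

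Since $H_n(E,E\smallsetminus B)$ has weights $\leq-n$, the object $C^\gr(E,B)$ is coconnective. So $\tau_{\geq0}C^\gr$ takes values in the heart, where it equals $H^\pure_*$. Summing $\tau_{\geq0}C^\gr\to C^\gr$ over $w$ gives a map $H^\pure_*\to C_*$ of lax symmetric monoidal functors to $\cD(\Q)$, with the required effect on homology. All objects in the model category of (H2) are fibrant. Hence this map is represented on a cofibrant replacement $Q$ of $H^\pure_*$.
\end{proof}

This truncation is the one used in \cite[\S2]{CH}, where purity makes both maps quasi-isomorphisms. Here only the first one is.

\begin{proof}[Proof of Proposition~\ref{zigzag}]
Applying Lemma~\ref{pure-part} to the operad $J$ gives maps of dg operads $J^0\xleftarrow{\sim}QJ\to C_*J$. It remains to compare $C_*J$ with $\tilde C_*J^u$.

Each space of $J^u$ is the one-point compactification $E^+$ of a vector bundle $E$ over a compact manifold $B$. Sending an isometry $i$ to $(i,i^*)$ embeds $(E,B)$ in the corresponding pair of $J$. On the $\alpha$-component, $B$ is the quotient by $Z_\alpha$ of the space of isometric $G$-embeddings $\alpha^*\bW\to V$. The inclusion of that space in $\Emb^G(\alpha^*\bW,V)$ is a homotopy equivalence, as is $Z_\alpha\to(Z_\alpha)_\CC$. Both actions are free, so the map on quotients is a homotopy equivalence. The bundle $E$ is the restriction of $N^G$. We obtain quasi-isomorphisms
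\begin{equation*}
C_*J\longleftarrow C_*(E)/C_*(E\smallsetminus B)\longrightarrow C_*(E^+)/C_*(E^+\smallsetminus B)\longleftarrow\tilde C_*(E^+).
\end{equation*}
They are induced by inclusions which commute with composition and direct sum. They are therefore maps of dg operads, and of symmetric monoidal dg categories for $\fc=\fh$. All constructions are natural for the inclusions of classes.
\end{proof}

\section{The case of ultra-commutative rings}\label{sec:ucom}

In this section $J$, $J^0$ and $J^u$ are the operads for $\fc=\fn$. We will prove Theorem~\ref{main}(2) by comparing free algebras. First we identify the algebraic side.

\begin{lem}\label{strict}
The $\infty$-category obtained from dg $J^0$-algebras by inverting the $\varphi$-equivalences is equivalent to $\cdga(\cA_\fn)$.
\end{lem}
\begin{proof}
Let $A$ be a commutative monoid in dg objects of $\cA_\fn$. The complexes $\iota A(c)=\Hom(\varphi P_c,A)$ form a $J^0$-algebra by Lemma~\ref{kunneth}: an operation $\xi$ sends $(x_1,\dots,x_m)$ to $\mathrm{mult}\circ(x_1\otimes\dots\otimes x_m)\circ\theta(\xi)$.

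Conversely, let $R$ be a dg $J^0$-algebra. The operations $\Delta$ make each $\varphi^GR$ a commutative dg algebra, since every permutation or composite of them gives the class of a point in the colimit. Elements $x_i\in R(c_i)$ define a map of presheaves $J^0(-;c_1,\dots,c_m)\to R$. Under Lemma~\ref{kunneth}, its image under $\varphi$ is
\begin{equation}\label{eq:action}
\mathrm{mult}\circ(\varphi x_1\otimes\dots\otimes\varphi x_m):\bigotimes_i\varphi P_{c_i}\to\varphi R,
\end{equation}
by associativity of the action. Thus \eqref{eq:action} commutes with $\sigma$. The maps $\varphi x_1\otimes\dots\otimes\varphi x_m$ are jointly surjective onto $(\varphi R)^{\otimes m}$, so the multiplication and unit of $\varphi R$ commute with $\sigma$.

The description \eqref{eq:action} also says that $R\to\iota\varphi R$ is a map of $J^0$-algebras, and the isomorphism $\varphi\iota A\to A$ is multiplicative by the definition of $\theta$. We conclude as in Corollary~\ref{derived-quotient}.
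\end{proof}

Let $H\subset G$ have finite index $n$, with monomial arrow $\nu:G\rightsquigarrow H$. The identification $\nu^*V=\Ind_H^GV$ is a point of $J((G,\Ind_H^GV);(H,V))$. For a $J^0$-algebra $R$, these points induce norm maps $\varphi^HR\to\varphi^GR$, compatible with conjugation in $G$. In the sums below, $H$ runs through the subgroups of finite index in $G$, and the subscript $G$ denotes coinvariants for conjugation.

We need one fact about wreath products. Call a homomorphism $G\to\Sigma_n\wr K$ \emph{transitive} if it is transitive on $\{1,\dots,n\}$. It is the same thing as a $G$-equivariant principal $K$-bundle over a finite transitive $G$-set, and its centralizer is the automorphism group of this structure. Taking the fibre over a point shows that $(H,\alpha)\mapsto\alpha\nu$ is a bijection from $G$-orbits of pairs $(H,[\alpha:H\to K])$ to conjugacy classes of transitive homomorphisms. It also shows that $Z_\alpha$ is normal in $Z_{\alpha\nu}$, with quotient the stabilizer of $[\alpha]$ in the finite group $N_G(H)/H$. Therefore the maps $Z_\alpha\to Z_{\alpha\nu}$ induce an isomorphism
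\begin{equation}\label{eq:wreath}
\Bigl(\bigoplus_H\bigoplus_{[\alpha:H\to K]}H_*BZ_\alpha\Bigr)_G\xrightarrow{\sim}\bigoplus_{[\gamma]\text{ transitive}}H_*BZ_\gamma.
\end{equation}
Moreover $\alpha\in\fs$ if and only if $\alpha\nu\in\fn$.

\begin{lem}\label{free}
Let $\TT M$ be the free $J^0$-algebra on a dg $\cJ_\fs$-module $M$. Products and norms induce an isomorphism
\begin{equation*}
\Sym\Bigl(\bigl(\textstyle\bigoplus_H\varphi^HM\bigr)_G\Bigr)\xrightarrow{\sim}\varphi^G\TT M.
\end{equation*}
In particular, $\TT$ preserves $\varphi$-equivalences.
\end{lem}
\begin{proof}
We have
\begin{equation*}
\TT M(a)=\bigoplus_{m\geq0}\Bigl(M^{\otimes m}\otimes_{\cJ_\fs^{\otimes m}}J^0(a;-,\dots,-)\Bigr)_{\Sigma_m}.
\end{equation*}
By Lemma~\ref{kunneth}, $\varphi^G\TT M$ is the symmetric algebra on its summand with $m=1$. We must show that the norms map $(\bigoplus_H\varphi^HM)_G$ isomorphically to this summand. We may forget the differential. Both sides preserve colimits in $M$, so we may take $M=P_{(K,W)}$. By \eqref{eq:stalk} and Lemma~\ref{composition}(2), in which $f_\nu=1$, the map is then the part of \eqref{eq:wreath} with $\alpha\in\fs$ and $\gamma\in\fn$. The last assertion holds because $G$ acts through $\pi_0G$ and we are in characteristic zero.
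\end{proof}

We also record a standard fact about localizing a monad.

\begin{lem}\label{monad}
Let $T$ be a monad on a presentable $\infty$-category $\mathcal C$ which preserves sifted colimits. Let $L:\mathcal C\to\mathcal C'$ be an accessible localization, and suppose that $T$ preserves $L$-equivalences. Then the $T$-algebras with local underlying object form the localization of $\Alg_T(\mathcal C)$ at the underlying $L$-equivalences. This category is monadic over $\mathcal C'$, and its forgetful functor preserves sifted colimits.
\end{lem}
\begin{proof}
Localize $\Alg_T(\mathcal C)$ at the free maps $Tf$, where $f$ runs through a generating set of $L$-equivalences. The local algebras are those with local underlying object. By the bar resolution, every underlying $L$-equivalence is inverted.

Conversely, underlying $L$-equivalences contain the $Tf$, satisfy two-out-of-three, and are closed under sifted colimits. They are closed under finite coproducts because $A\sqcup B=|T(T^\bullet A\sqcup T^\bullet B)|$. So they form a strongly saturated class, and are exactly the inverted maps. The reflection therefore covers $L$. It follows that the forgetful functor to $\mathcal C'$ preserves sifted colimits. As it is a conservative right adjoint, it is monadic.
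\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
In characteristic zero, the $\infty$-category of algebras over a dg operad is invariant under quasi-isomorphisms of operads, and its sifted colimits are computed colourwise \cite{Hin}. So $J^0$-algebras are monadic over $\cD(\cJ_\fs)$. By Lemmas~\ref{strict}, \ref{free} and \ref{monad}, $\cdga(\cA_\fn)$ is monadic over $\cD(\cA_\fs)=\cD(\cA)$, with free functor induced by $\TT$.

On the topological side, $\ucom$ underlies a topological model category lifted from the positive global model structure, and its cofibrations are h-cofibrations of orthogonal spectra \cite[\S5.4]{Sch}. Geometric realizations and transfinite compositions of commutative ring spectra are formed on underlying spectra. For Reedy cofibrant diagrams the degeneracies, respectively the transition maps, are h-cofibrations, so these constructions are homotopy colimits of spectra as well. Thus $\ucom\to\Sp$ preserves sifted colimits and is monadic. Its left adjoint is $\PP X=\bigvee_n\PP^nX$, with $\PP^nX=X^{\wedge n}/\Sigma_n$ for positively cofibrant $X$.

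We now construct the comparison functor. For $W\neq0$ the spectrum $F_{K,W}$ is positively cofibrant, and
\begin{equation}\label{eq:powers}
\PP^nF_{K,W}=F_{\Sigma_n\wr K,\,W^n}.
\end{equation}
So a point of $J^u(a;c_1,\dots,c_m)$ is a morphism $F_{G,V}\to\bigwedge_i\PP^{n_i}F_{K_i,W_i}$, and operad composition is substitution of such morphisms. If $R$ is a commutative orthogonal ring spectrum, the pointed spaces $R(V)^G=\mathrm{map}(F_{G,V},R)$ therefore form a $J^u$-algebra. Take chains, restrict along the zigzag of Proposition~\ref{zigzag}, and apply $\varphi$. By Remark~\ref{point-set} this inverts global equivalences, and defines a functor
\begin{equation*}
\Psi:\ucom\to\cdga(\cA_\fn)
\end{equation*}
which covers $\varphi Y:\Sp\to\Sp_\Q\simeq\cD(\cA)$.

We claim that $\Psi$ preserves free objects. By Lemma~\ref{free}, this means that for all $X\in\Sp$ and all $G$ the map given by products and norms,
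\begin{equation}\label{eq:free}
\Sym\Bigl(\bigl(\textstyle\bigoplus_H\Phi^H_*X\otimes\Q\bigr)_G\Bigr)\to\Phi^G_*(\PP X)\otimes\Q,
\end{equation}
is bijective. The class of $X$ for which this holds is closed under sifted colimits, as the two functors being compared preserve them. It is closed under finite sums, as both sides take these to tensor products. So it is closed under all colimits. The $F_{K,W}$ with $W\neq0$ are compact generators by (S1) and (S2), and $F_{K,W\oplus\CC}\simeq\Sigma^{-2}F_{K,W}$. It therefore suffices to treat $X=F_{K,W}$.

By \eqref{eq:powers} and the computation in the proof of part (1), the target of \eqref{eq:free} is, up to even shifts,
\begin{equation*}
\bigoplus_{n\geq0}\ \bigoplus_{[\gamma:G\to\Sigma_n\wr K]}H_*BZ_\gamma,
\end{equation*}
where $\gamma$ now runs through all homomorphisms. Products and norms are classes of points in $J^u$, so they are unaffected by the zigzag. They act by direct sum and by induction of embeddings. They are thus induced by the inclusions $Z_\gamma\times Z_{\gamma'}\to Z_{\gamma\sqcup\gamma'}$ and $Z_\alpha\to Z_{\alpha\nu}$.

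Decompose $\gamma$ into pairwise nonconjugate transitive homomorphisms $\gamma_j$, with multiplicities $m_j$. Then $Z_\gamma=\prod_j\Sigma_{m_j}\wr Z_{\gamma_j}$, and so
\begin{equation*}
H_*BZ_\gamma=\bigotimes_j\Sym^{m_j}H_*BZ_{\gamma_j}.
\end{equation*}
Hence the target of \eqref{eq:free} is the symmetric algebra on its transitive summands. By \eqref{eq:wreath}, the norms identify the sum of these with $(\bigoplus_H\Phi^H_*X\otimes\Q)_G$. This proves the claim.

By \eqref{eq:free}, $\PP$ preserves rational equivalences. Lemma~\ref{monad} then shows that $\ucom_\Q$ is monadic over $\Sp_\Q$, with free objects the rationalizations of the $\PP X$. So $\Psi:\ucom_\Q\to\cdga(\cA_\fn)$ is a functor between monadic $\infty$-categories over $\Sp_\Q\simeq\cD(\cA)$ which commutes with the forgetful functors and preserves free objects. Such a functor is an equivalence \cite[4.7.3.16]{Lur}.
\end{proof}

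\end{document}
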